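\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}

\newcommand{\f}{{\mathbb F}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title[Intersections of lines and finite subfields]
{Intersections of lines in dimension 3\\ and finite subfields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor, the largest number of intersection
points of $m$ lines in 3-space over a field of characteristic $p$, assuming
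that $m$ is at most a fixed power of $p$ and every quadric contains
$O(\sqrt m)$ of the lines. Any excess over $m^{3/2}$ is governed by the finite
subfields. For large $p$ the estimate holds for every $m$, up to a factor $m^\epsilon$.
\end{abstract}

\maketitle

By a theorem of Guth and Katz \cite{GK}, $m$ real lines in 3-space have
$O(m^{3/2})$ intersection points, unless many of them lie on a plane or a quadric.
Koll\'ar \cite{Kol} proved the same in characteristic $p$ for $m<p^2$.
For larger $m$ the estimate fails, and at the end of \cite[Sec.4]{Kol} he asks
whether finite subfields account for all such failures. We show that, in large
characteristic, they do, and we compute the size of the effect.

\begin{defn}\label{defn}
For a set of lines $\cL$ put $I(\cL):=\sum_P \bigl(r(P)-1\bigr)$, where $P$ runs
through the intersection points and $r(P)$ lines pass through $P$.
For a field $K$ of characteristic $p>0$ put
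$$
\Phi_K(m):=\max\Bigl\{\sqrt m,\ \ \max_{q,n}\ \min\bigl\{q^n,\ m/q^{n-1}\bigr\}\Bigr\},
$$
where $\f_q$ runs through the finite subfields of $K$ and $n$ through the
integers $n\geq 2$ with $q^n\leq |K|$. Quadrics are allowed to be reducible, so
a bound for the number of lines on a quadric also applies to planes.
\end{defn}

\begin{thm}\label{main.thm}
Let $K$ be a field of characteristic $p>0$ and $\cL$ a set of $m$ lines in
$K^3$, at most $s$ of which lie on any quadric.
\begin{enumerate}
\item For every $h$ there is a $C_h$ such that, if $m\leq p^h$, then
$$
I(\cL)\leq C_h\cdot m\bigl(\Phi_K(m)+s\bigr).
$$
\item For every $\epsilon>0$ there is a $C_\epsilon$ such that, if $p\geq C_\epsilon$,
then for every $m$
$$
I(\cL)\leq C_\epsilon\cdot m^{1+\epsilon}\bigl(\Phi_K(m)+s\bigr).
$$
\end{enumerate}
\end{thm}

The function $\Phi_K$ is optimal for every field $K$ and every $m\leq |K|^2$.

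\begin{exmp}\label{sharp.exmp}
Let $V\subset K$ be an $\f_q$-subspace of dimension $n\geq 2$ and
$\lambda:V\to\f_q$ a nonzero linear map. Choose $S,T\subset V$, where $T$ is a
union of cosets of $\ker\lambda$. For $u\in S$ and $v\in T$ take the 2 lines
$$
\bigl(y=u,\ z=\lambda(u)x+v\bigr)\qtq{and}\bigl(x=u,\ z=\lambda(u)y+v\bigr).
$$
Since $\lambda(y)x-\lambda(x)y\in\ker\lambda$ for $x,y\in V$, each of the $|S|^2|T|$ points
$\bigl(x,y,\lambda(y)x+v\bigr)$ with $x,y\in S$ and $v\in T$ lies on a line of each kind.

A plane $(y=u)$ contains at most $|T|$ lines of the first kind. In any other plane
these lines are parallel and have different values of $u$, so there are at most $q^{n-1}\leq|T|$ of them.
An irreducible quadric is either a cylinder, or it contains at most 2 lines
in each of the $q$ directions. Thus every quadric contains at most $2|T|$ lines of each kind.

If $k:=\min\{q^n,m/q^{n-1}\}>\sqrt m$, take $|S|=\lfloor k\rfloor$ and let $|T|$ be
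the largest multiple of $q^{n-1}$ not exceeding $m/k$. We get at most $2m$
lines, with $s\leq 4\sqrt m$ and $I(\cL)\geq mk/8$.
For $k=\sqrt m$ the same is achieved by a grid, that is, by $\lambda=0$ and any
$S=T\subset K$ of size $\lfloor\sqrt m\rfloor$.
\end{exmp}

Note that $\min\{q^n,m/q^{n-1}\}\leq\sqrt{qm}$, and a subfield affects $\Phi_K(m)$
only if $q<\sqrt m$. For finite fields we get the following.

\begin{cor}\label{finite.cor}
Let $\cL$ be a set of $m$ lines in $\f_{p^N}^3$, at most $s$ of which lie on any
quadric. Let $q$ be the order of the largest proper subfield of $\f_{p^N}$,
where $N\geq 2$. Then
\begin{enumerate}
\item $I(\cL)\leq C_N\bigl(q^{1/2}m^{3/2}+ms\bigr)$ for every $p$ and $m$, and
\item $I(\cL)\leq C_\epsilon m^{\epsilon}\bigl(q^{1/2}m^{3/2}+ms\bigr)$
for every $N$ and $m$, provided $p\geq C_\epsilon$. \qed
\end{enumerate}
\end{cor}

Thus, for fixed large $p$, the exponent $\frac32+\epsilon$ holds uniformly over the fields $\f_{p^N}$
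with $N$ prime, for any number of lines.

\begin{say}[Comparison with previous results]\label{compare.say}
The estimate of \cite[39--40]{Kol}, its bipartite forms \cite{Rud,deZ} and
its extension to curves \cite{GZ} need a restriction such as $m=O(p^2)$, unless the field is $\f_p$.
Outside this range \cite[39]{Kol} indicates the exponent $7/4$.
Counterexamples to the characteristic 0 estimates, coming from Hermitian surfaces, appear in
\cite{MT,EH} and \cite[Exmp.35]{Kol}; they correspond to $n=2$.

Recently Lewko \cite{Lew} and Miao--Xie \cite{MX} proved the
Szemer\'edi--Trotter theorem in characteristic $p$, with an extra term that is
sharp for prime fields. Building on this, \cite{PSTX} gives the Guth--Katz bound
for points of multiplicity $\geq 3$, assuming $m<p^2/6$. These estimates involve
the characteristic but do not distinguish between fields of the same characteristic.
For fields that have a valuation with finite residue field, \cite{BM,Tar} give power
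savings for general algebraic incidence relations.
The expectation that finite subfields are the only source of excess incidences
is formulated, in model theoretic terms, in \cite{Hru}.

Two limitations should be pointed out. The proof does not give explicit constants.
Also, Theorem \ref{main.thm} says nothing when $p$ is a small prime and
$m\to\infty$; that case of the question is not settled here.
\end{say}

\begin{say}[Outline of the proof]\label{outline}
Let $\sigma$ denote the $p$th power map. There are 4 steps.

(\ref{outline}.1) Instead of a surface of large degree, we find a hypersurface in a product of 3-spaces that
contains $\ell\times\sigma\ell\times\cdots\times\sigma^j\ell$ for many of the lines $\ell$ and has
degree $o(p)$ in each factor. The sampling argument is the degree reduction of
\cite{GK}. Treating $x$ and $x^p$ as independent variables goes back to the
Stepanov--Bombieri method \cite{Bom}.

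(\ref{outline}.2) We pass to an ultraproduct, which has characteristic 0, and choose a generic
intersection point. The Hessian at this point splits the factors into blocks of bounded size.

(\ref{outline}.3) On each block there is an equation of bounded degree. This takes the place
of the Monge--Salmon--Cayley theorem. The argument is modeled on the use of chains of
Segre varieties in CR geometry \cite{Web,BER}.

(\ref{outline}.4) A block with one factor gives a plane or a quadric. Any other block leads to
a finite dimensional difference variety for some power $\sigma^g$. As in the
jet space argument of Pillay and Ziegler \cite{PZ}, the intersection points on a
line are then parametrized by points over the fixed field of $\sigma^g$, and these can be counted.
\end{say}

\section{Low degree hypersurfaces}

\begin{say}[Set-up]\label{setup}
Suppose that Theorem \ref{main.thm} fails. We get a sequence of
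counterexamples, whose index we suppress. Limits and the symbols
$O,o$ refer to a fixed non-principal ultrafilter. Set $k:=I(\cL)/m$ and
$\Phi:=\Phi_K(m)$. Then $k\leq m$, $k\leq|K|$, and we are in one of 2 cases.
\begin{enumerate}
\item[(A)] $\log_pm$ is bounded and $k/(\Phi+s)\to\infty$.
\item[(B)] $\log_pm\to\infty$, $p\to\infty$ and $k\geq m^{\epsilon}(\Phi+s)$ for a fixed $\epsilon>0$.
\end{enumerate}
In case (A) we have $m\to\infty$, hence again $p\to\infty$.

At every intersection point $P$ arrange the lines through $P$ into
$\lfloor r(P)/2\rfloor$ disjoint pairs. These pairs form a graph on $\cL$ with at least $mk/2$
edges, and different edges at a line $\ell$ give different points of $\ell$.
After repeatedly deleting vertices of degree $<k/4$, we still have
$\geq mk/4$ edges and every degree is $\geq k/4$.
\end{say}

\begin{lem}\label{param.lem}
There are integers $j,t\geq 0$ and $D\geq 1$ such that
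\begin{enumerate}
\item $D=o(p)$ and $j=O(t+1)$,
\item $(j+t+1)^cDp^{j+t}=o(k)$ for every fixed $c$,
\item $1600\,Dp^j\,m/k\leq (D^2/6)^{j+1}$ and
\item $p^j=O(m/k)$ in case {\rm(A)}, while $p^j\leq m^{1+o(1)}/k$ and $t\to\infty$ in case {\rm(B)}.
\end{enumerate}
\end{lem}

Proof. In case (A) take $t=0$. If $m=o(p^2)$ then $j=0$ and $D=\lceil\sqrt m\rceil$ work.
Otherwise $p=o(k)$, and we let $j\geq 0$ be the smallest integer such that
$m/k=o(p^{j+1})$. Then (4) holds, and so does (3) if $D/p$ tends to $0$ slowly enough.
For (2) we check that $p^{j+1}=o(k)$, where we may assume that $j\geq 1$.
Since $p^j=O(m/k)=o(k)$, we have $p^{j+1}\leq|K|$. Therefore
$\min\{p^{j+1},m/p^j\}\leq\Phi=o(k)$. As $k=O(m/p^j)$, the minimum is $p^{j+1}$.

In case (B) take $D=\lfloor p/\log p\rfloor$ and $t=\lfloor\epsilon\log_pm\rfloor$. Let
$j$ be the smallest integer such that $1600\,m/k\leq(D^2/6p)^{j+1}$. Since
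$D^2/6p=p^{1-o(1)}$, we get (1), (3) and (4). Finally $p^{j+t+1}\leq m^{1/2+o(1)}$ and
$j+t=O(\log m)$, which gives (2). \qed

\begin{say}[Notation]\label{notation}
We now replace $K$ by the perfect closure of $K(T)$. This changes neither the
finite subfields nor $s$, since containing a line is a linear condition on quadrics.
The symbols $\Phi$ and $|K|$ continue to refer to the original field.

After a general change of coordinates, every line can be written as
$$
\ell=(y=ax+b,\ z=cx+e),
$$
and adjacent lines have different values of $a$. We work on the product of
$j+1$ affine 3-spaces, with coordinates $X_i,Y_i,Z_i$ for $0\leq i\leq j$. We call $i$ the
{\it level} of these variables and write $\nabla_i$ for the gradient with respect to them. Set
$$
\Pi(\ell):=\ell\times\sigma\ell\times\cdots\times\sigma^j\ell
\qtq{and}\tilde P:=(P,\sigma P,\dots,\sigma^jP).
$$
Then $X_0,\dots,X_j$ are coordinates on $\Pi(\ell)$.

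If $f(X_0,\dots,X_r)\neq 0$ has degree
$\leq d<p$ in each variable then, by the uniqueness of base $p$ expansions,
$$
f\bigl(X,X^p,\dots,X^{p^r}\bigr)\ \mbox{ is nonzero and has degree }\leq 2dp^r.
\eqno{(\ref{notation}.1)}
$$
\end{say}

\begin{lem}\label{interp.lem}
After passing to a subgraph with $\geq mk/8$ edges, there is a polynomial $G\neq 0$,
of degree $\leq D$ in each level, that vanishes on every $\Pi(\ell)$.
\end{lem}

Proof. Set $D_1=2Dp^j$ and select each line independently with probability $400D_1/k$.
Call a line good if more than $D_1$ of its neighbors are selected. By Chebyshev's
inequality, a line is good with probability $\geq 49/50$. So there is a selection of
at most $800D_1m/k$ lines for which at least half of the edges join good lines.

Vanishing on $\Pi(\ell)$ imposes $(D+1)^{j+1}$ linear conditions, and there are
$\binom{D+3}{3}^{j+1}$ coefficients. By (\ref{param.lem}.3), some $G\neq 0$ vanishes on
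$\Pi(\ell)$ for every selected line. If $\ell$ is good then $G(\tilde P)=0$ for more than $D_1$
points $P\in\ell$. Hence $G$ vanishes on $\Pi(\ell)$ by (\ref{notation}.1). \qed

\begin{lem}\label{smooth.lem}
One can assign to every line a polynomial $F_\ell\neq 0$, of degree $\leq D$ in each level, such that
\begin{enumerate}
\item $F_\ell$ vanishes on $\Pi(\ell)$,
\item if level $i$ occurs in $F_\ell$ then $\nabla_iF_\ell$ is not identically $0$ on $\Pi(\ell)$ and
\item $F_\ell=F_{\ell'}$ for all but $o(mk)$ edges $\{\ell,\ell'\}$.
\end{enumerate}
\end{lem}

Proof. Start with $G$. For each level $i$ that occurs in $G$, list the iterated partial derivatives
of $G$ in the level $i$ variables in degree-lexicographic order. Let $H_i$ be the
first one that does not vanish on $\Pi(\ell)$, if there is any.

If some $H_i$ does not exist, take the least such $i$. View $G$ as a polynomial in
$X_i,Y_i,Z_i$. Since $D<p$, Taylor's formula shows that its coefficients vanish on $\Pi(\ell)$.
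Replace $G$ by the first nonzero coefficient and start again.

After at most $j+1$ rounds, every $H_i$ exists. Write $H_i$, by a fixed rule, as a first derivative of an
earlier member $G_i$ of its list. Set $F_\ell=\sum c_iG_i$, where the $c_i\in K$ are
general and the same for all lines. Then (1) and (2) hold.

By (\ref{notation}.1), there are only $o(k)$ points $P\in\ell$ for which one of the $H_i$, in one of the rounds,
vanishes at $\tilde P$. For any other $P$, the procedure gives the same result if we test
vanishing at $\tilde P$ instead of vanishing on $\Pi(\ell)$. This proves (3). \qed
\medskip

We delete the exceptional edges in (\ref{smooth.lem}.3). At least $mk/10$ edges remain.

\section{A generic intersection point}

\begin{say}[Choosing an edge]\label{generic}
Let $\bK$ be the ultraproduct of the fields $K$. It has characteristic 0 and carries
automorphisms $\sigma^i$, where $i$ may be a nonstandard integer. We also use
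ultraproducts of polynomials and of finite sets; these are called {\it internal.}
From now on, a {\it finite} set is one that is finite in the usual sense.

An internal object is {\it $\ell$-definable} if it is given by a first order formula
in terms of $\ell$, our data (the graph, the map $\ell\mapsto F_\ell$ and $j,t$) and finitely many
integers in $[0,j+t]$. To be specific, use the hereditarily finite sets over the fields
$K$ as structures. All that matters is that there are only countably many formulas.

We claim that there is an edge $\{\ell,\ell'\}$ of the ultraproduct graph
such that the point $P=\ell\cap\ell'$ has the following property, for $\ell$ and also for $\ell'$.
\medskip

(\ref{generic}.1) If an $\ell$-definable set $B\subset\ell$ contains $P$ then
$k=O\bigl((j+t+1)^c|B|\bigr)$ for some fixed $c$.
\medskip

Indeed, suppose that the $r$th formula has $c$ integer parameters. On each line, take the union
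of those sets defined by this formula that have at most $2^{-r}(j+t+1)^{-c}k/20$ elements.
These unions contain the points of at most $2^{-r}mk/20$ edges. So any finite number of
formulas leave some edge untouched and, by countable saturation, so do all of them together.

Fix such an edge. Write $P=(x,y,z)$ and $x_i=\sigma^ix$, and similarly for other elements of
$\bK$. By (\ref{notation}.1) and (\ref{param.lem}.2) we get the following.
\medskip

(\ref{generic}.2) If an $\ell$-definable (or $\ell'$-definable) polynomial has degree $O(D)$ in each of
$X_0,\dots,X_{j+t}$ and vanishes at $(x_0,\dots,x_{j+t})$, then it is $0$.
\medskip

Let $E\subset\bK$ be the field of $\ell$-definable elements, $E'$ the field of
$\ell'$-definable elements and $E_0:=E\cap E'$. These fields are stable under $\sigma^{\pm i}$
for $0\leq i\leq j+t$. By (\ref{generic}.2), the elements $x_0,\dots,x_{j+t}$ are
algebraically independent over $E$, and also over $E'$.
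\end{say}

\begin{say}[Tangent planes]\label{planes}
Set $F:=F_\ell=F_{\ell'}$ and let $J$ be the set of levels that occur in $F$.
Let $R$ be the ring generated by the variables of these levels and by the partial derivatives
of $F$ of finite order $\geq 0$. Let $\fp\subset R$ be the ideal of elements that vanish at $\tilde P$
and $\kappa\subset\bK$ its residue field. By (\ref{generic}.2), the elements of $\fp$
vanish on $\Pi(\ell)$ and on $\Pi(\ell')$.

The lines have directions $v=(1,a,c)$ and $v'=(1,a',c')$, which span a plane
$dz=\alpha\,dx+\beta\,dy$. For $i\in J$, the covector $\nabla_iF(\tilde P)$ is nonzero and
kills $v_i,v'_i$. Thus $F_{Z_i}\notin\fp$, and the functions
$-F_{X_i}/F_{Z_i}$ and $-F_{Y_i}/F_{Z_i}$ take the values $\alpha_i$ and $\beta_i$ at $\tilde P$. Set
$$
U_i:=\frac{\partial}{\partial X_i}-\frac{F_{X_i}}{F_{Z_i}}\frac{\partial}{\partial Z_i}
\qtq{and}
V_i:=\frac{\partial}{\partial Y_i}-\frac{F_{Y_i}}{F_{Z_i}}\frac{\partial}{\partial Z_i}.
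$$
Since $F$ vanishes on $\Pi(\ell)$ and on $\Pi(\ell')$, we have
$$
U_i+a_iV_i=v_i\ \mbox{ along }\Pi(\ell)\qtq{and}U_i+a'_iV_i=v'_i\ \mbox{ along }\Pi(\ell').
\eqno{(\ref{planes}.1)}
$$
As $a_i\neq a'_i$, both $U_i$ and $V_i$ preserve $\fp R_\fp$. Hence they induce derivations of $\kappa$.
\end{say}

\begin{say}[The Hessian]\label{hessian}
Let $R_i$ and $R'_i$ be the restrictions of $-F_{Y_i}/F_{Z_i}$ to $\Pi(\ell)$ and to $\Pi(\ell')$.
These are internal rational functions of $X_0,\dots,X_j$. Let $A_{il}$ and $A'_{il}$ be their
derivatives with respect to $X_l$ at $\tilde P$. By (\ref{generic}.2), and since $D=o(p)$,
we have $A_{il}=0$ iff $R_i$ does not depend on $X_l$. The same holds for $A'_{il}$ and $R'_i$.

Set $\lambda_i:=(a_i-a'_i)F_{Z_i}(\tilde P)\neq 0$. Along $\Pi(\ell')$ we have
$$
v_i\cdot\nabla_iF=F_{Z_i}\cdot\bigl(c_i-c'_i-(a_i-a'_i)R'_i\bigr).
$$
The second factor vanishes at $\tilde P$. So the Hessian of $F$ at $\tilde P$
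takes the value $-\lambda_iA'_{il}$ on $(v_i,v'_l)$. Computing along $\Pi(\ell)$ instead gives
$\lambda_lA_{li}$. We can thus set
$$
H_{il}:=\lambda_iA'_{il}=-\lambda_lA_{li}\qtq{for}i,l\in J.
\eqno{(\ref{hessian}.1)}
$$
For $i\neq l$ draw an arrow $i\to l$ if $H_{il}\neq 0$. Then $i$ and $l$ are joined,
in at least one direction, iff $R_i$ or $R'_i$ depends on $X_l$. The connected
components of the underlying undirected graph on $J$ are called {\it blocks.}
\end{say}

\begin{lem}\label{gap.lem}
Any 2 elements of a block differ by more than $t$. In particular, blocks are finite.
\end{lem}

Proof. Assume that $i,i+\delta\in J$ and $0<\delta\leq t$. Applying $\sigma^\delta$ to
$R_i(x_0,\dots,x_j)=\beta_i$ gives that
$$
\bigl(\sigma^\delta R_i\bigr)(x_\delta,\dots,x_{j+\delta})=R_{i+\delta}(x_0,\dots,x_j).
$$
By (\ref{generic}.2) this is an identity of rational functions, and the same applies to $R'_i$.
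So, if $l$ is joined to $i$, then $l+\delta\in J$ and it is joined to $i+\delta$.
A block $C$ containing both $i$ and $i+\delta$ would therefore satisfy $C+\delta\subset C$.
This is impossible since $C$ has a largest element. Finiteness follows from $j=O(t+1)$. \qed

\section{Equations of bounded degree}

The next lemma is an algebraic form of the following assertion. If a submanifold of a
product of 3-spaces meets the fibers in each direction in doubly ruled surfaces, then
the chains of lines that start at a given point stay in an algebraic hypersurface.

\begin{lem}\label{alg.lem}
Let $\kappa$ be a field of characteristic $0$ and $\bx\in(\kappa^3)^r$. Let $\fg$ be a
$\kappa$-vector space of derivations of $\kappa$, closed under brackets, such that
$\delta\mapsto\delta\bx$ is injective on $\fg$. Assume the following for $i=1,\dots,r$.
\begin{enumerate}
\item $\fg\bx$ meets the $i$th summand $\kappa^3$ in a plane, spanned by
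$U_i\bx=(1,0,\alpha_i)$ and $V_i\bx=(0,1,\beta_i)$, where $U_i,V_i\in\fg$.
\item The entries of $(U_i+SV_i)^N\bx$ for $N\geq 2$, viewed as polynomials in a constant
indeterminate $S$, have at least 2 common roots in some extension of $\kappa$.
\end{enumerate}
Let $\kappa_0$ be the smallest subfield that contains the entries of $\bx$ and is stable under all the $U_i,V_i$.
Then $Q(\bx)=0$ for some polynomial $Q\neq 0$ whose coefficients lie in $\kappa_0$ and are killed by
all the $U_i,V_i$.
\end{lem}

Proof. Set $d:=\dim\fg$. By (1), $d<3r$. Choose entries $\zeta_1,\dots,\zeta_d$ of $\bx$ and a basis
$\delta_1,\dots,\delta_d$ of $\fg$ such that $(\delta_a\zeta_b)$ is the identity matrix.
The $\delta_a$ commute. Let $\kappa_1$ be the algebraic closure of the field generated by $\bx$ and
its iterated $\delta$-derivatives, and set $\fg_1:=\sum\kappa_1\delta_a$.
The space $\fg\bx$ is defined over $\kappa_1$. Hence $U_i,V_i\in\fg_1$ by (1), and $\kappa_0\subset\kappa_1$.

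(\ref{alg.lem}.3) {\it Straight vector fields.} The ideal of $\kappa_1[S]$ generated by the polynomials in (2) is
stable under $U_i+SV_i$. Assume first that it has a generator $f\neq 0$, and let $a$ be a root of $f$.
Since $f$ divides $(U_i+SV_i)f$, comparing the orders of vanishing at $S=a$ gives that $(U_i+aV_i)a=0$.
So $\xi:=U_i+aV_i$ satisfies $\xi^2\bx=0$. If the ideal is zero, the same holds for $a=0$ and $a=1$.
Thus we get $\xi_1,\dots,\xi_{2r}\in\fg_1$ that have the same span as the $U_i,V_i$ and satisfy
$\xi_b^2\bx=0$.

(\ref{alg.lem}.4) {\it The flows are algebraic.} Let $\xi$ be one of these fields and
$\phi:=\exp(T\xi)$, an automorphism of $\kappa_1[[T]]$. We claim that $\phi f$ is algebraic over
$\kappa_1(T)$ for every $f\in\kappa_1$.

The elements $f$ with this property form an algebraically closed subfield. It contains the entries of
$\bx$ since $\phi\bx=\bx+T\xi\bx$. So it is enough to show that it is stable under the $\delta_b$.
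As $\phi^{-1}\delta_a\phi\in\fg_1[[T]]$, we have the chain rule
$$
\delta_a(\phi f)=\textstyle\sum_b\ \delta_a(\phi\zeta_b)\cdot\phi(\delta_bf).
$$
The matrix $\bigl(\delta_a(\phi\zeta_b)\bigr)$ has entries in $\kappa_1[T]$ and it is the identity modulo $T$.
Also, $\delta_a$ maps algebraic power series to algebraic ones. Solving for $\phi(\delta_bf)$ proves the claim.

(\ref{alg.lem}.5) {\it Chains.} Repeat the list $\xi_1,\dots,\xi_{2r}$ periodically and set
$$
\bx_N:=\exp(T_1\xi_1)\cdots\exp(T_N\xi_N)\,\bx.
$$
By (\ref{alg.lem}.4) and induction, the entries of $\bx_N$ are algebraic over $\kappa_1(T_1,\dots,T_N)$.
Each $\partial\bx_N/\partial T_b$ is obtained by applying a conjugate of $\xi_b$ to $\bx_N$,
so it is a linear combination of $\delta_1\bx_N,\dots,\delta_d\bx_N$.
By the Jacobian criterion, $\bx_N$ has transcendence degree $\leq d<3r$ over $\kappa_1$.

The ideals of relations of the $\bx_N$ over $\kappa_1$ thus form a decreasing chain of nonzero primes in a
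polynomial ring. Such a chain stabilizes, so some $\sum q_\mu X^\mu\neq 0$ vanishes at every $\bx_N$.
Expanding in the $T_b$ gives that
$$
\textstyle\sum_\mu\ q_\mu\cdot W(\bx^\mu)=0
\eqno{(\ref{alg.lem}.6)}
$$
for every word $W$ in the $\xi_b$, hence for every word in the $U_i,V_i$.
The latter linear system is defined over $\kappa_0$. Take a nonzero solution in $\kappa_0$ with minimal support
and one entry equal to $1$. Applying $U_i$ to (\ref{alg.lem}.6) shows that $(U_iq_\mu)$ is a
solution with smaller support, so it is zero. The same holds for $V_i$.
The empty word now gives the required equation. \qed

\begin{prop}\label{bounded.prop}
Let $C$ be a block. There is an ordinary polynomial $Q\neq 0$ in the variables of the levels $i\in C$,
with coefficients in $E_0$, such that $Q(\tilde P)=0$.
\end{prop}

Proof. We apply Lemma \ref{alg.lem} to the field $\kappa$ of (\ref{planes}) and to $\bx=(\sigma^iP:i\in C)$.
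Let $\fg$ be spanned by the $U_i,V_i$ with $i\in C$ and by their iterated brackets. Its elements are
induced by vector fields that differentiate only in the levels $i\in C$ and kill $F$.
This gives the injectivity and (\ref{alg.lem}.1). By (\ref{planes}.1), $a_i$ and $a'_i$ are common roots in (\ref{alg.lem}.2).
We get a polynomial $Q$, and it remains to show that its coefficients are in $E_0$.

Let $i\in C$ and $l\in J\setminus C$. Neither $R_i$ nor $R'_i$ depends on $X_l$. By (\ref{planes}.1),
the restrictions of $-F_{X_i}/F_{Z_i}$ to $\Pi(\ell)$ and $\Pi(\ell')$ are
$c_i-a_iR_i$ and $c'_i-a'_iR'_i$. Therefore $U_l,V_l$ kill $\alpha_i,\beta_i\in\kappa$, and the same holds with $i,l$
interchanged. So $U_l,V_l$ commute with $U_i,V_i$ on $\kappa$. Since they kill $\bx$, they kill all of $\kappa_0$.

Thus a coefficient of $Q$ is of the form $f(\tilde P)$, where $f\in R_\fp$ and $U_lf,V_lf$ vanish at $\tilde P$
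for every $l\in J$. Then all partial derivatives of $f|_{\Pi(\ell)}$ vanish identically.
Its degrees are $o(p)$, so $f|_{\Pi(\ell)}$ is constant. Hence $f(\tilde P)\in E$ and, in the same way,
$f(\tilde P)\in E'$. \qed

\section{Counting intersections}

\begin{say}[Planes and quadrics]\label{quadrics}
First assume that some block has only one element. By Proposition \ref{bounded.prop}, the Zariski closure $S$ of
$P$ over $E_0$ has dimension $\leq 2$. It contains $\ell$ and $\ell'$ by (\ref{generic}.2), and it is
smooth at its generic point $P$. So $S$ is a surface with 2 lines through its generic point.
Its geometric components are therefore planes or quadrics; see for instance \cite[54--55]{Kol}.

Thus $S$ contains $O(s)$ of our lines. The points where the other ones meet $\ell$ form an $\ell$-definable set
that contains $P$. Now (\ref{generic}.1) gives $k=O(s)$ in case (A) and $k\leq m^{o(1)}s$ in case (B). Both are
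impossible.
\end{say}

\begin{say}[Larger blocks]\label{larger}
From now on $C$ is a block with at least 2 elements. Take $Q$ as in
Proposition \ref{bounded.prop}, of the smallest possible degree. It vanishes on $\Pi(\ell)$ and $\Pi(\ell')$ by (\ref{generic}.2).

If level $i$ occurs in $Q$ then $\nabla_iQ(\tilde P)\neq 0$, so this gradient is a nonzero multiple of
$(-\alpha_i,-\beta_i,1)$. By (\ref{generic}.2), $R_i$ and $R'_i$ are then the restrictions of $-Q_{Y_i}/Q_{Z_i}$.
Hence every level joined to $i$ also occurs in $Q$. We conclude that all levels of $C$ occur, and that
$$
R_i\in E(X_l:l\in C)\qtq{and}R'_i\in E'(X_l:l\in C)\qtq{for}i\in C
\eqno{(\ref{larger}.1)}
$$
are ordinary rational functions.

The polynomial $F$ is not needed any more. We apply a power of $\sigma$ to $Q$, to the $R_i,R'_i$ and to
(\ref{hessian}.1), and assume that $\min C=0$. Set $w:=\max C\leq j$ and $\Delta:=C-C$.
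Let $\Gamma$ be the group of (possibly nonstandard) integers generated by $C$.
It is a free abelian group of finite rank, and $\sigma^\gamma$ preserves $E,E',E_0$ for $\gamma\in\Gamma$.

Let $\partial$ be a derivation of $\bK$ over $E$ and $\partial'$ a derivation of $\bK$ over $E'$. Set
$$
\omega_\gamma:=\partial x_\gamma\cdot\partial'\beta_\gamma+\partial\beta_\gamma\cdot\partial'x_\gamma
\qtq{for}\gamma\in\Gamma.
$$
Write $u_i=\partial x_i$ and $u'_i=\partial'x_i$. By (\ref{larger}.1) we have
$\partial\beta_i=\sum_lA_{il}u_l$ and $\partial'\beta_i=\sum_lA'_{il}u'_l$. So (\ref{hessian}.1) gives that
$$
\lambda_i\omega_i=u_i\textstyle\sum_{l\neq i}H_{il}u'_l\ -\ u'_i\sum_{l\neq i}H_{li}u_l\qtq{for}i\in C.
\eqno{(\ref{larger}.2)}
$$
The right hand sides add up to $0$. The same formulas, with conjugated coefficients, hold on each
translate $C+\gamma$. Therefore
$$
\textstyle\sum_{i\in C}\ \sigma^\gamma(\lambda_i)\,\omega_{i+\gamma}=0\qtq{for every}\gamma\in\Gamma.
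\eqno{(\ref{larger}.3)}
$$
\end{say}

The following lemma says that the $\omega_\gamma$ determine the $\partial x_\gamma$ up to one parameter.
Its role is similar to that of the linear Kneser theorem \cite{HLX} for products of subspaces.

\begin{lem}\label{prop.lem}
Let $\Sigma\subset\Gamma$ be a finite set that contains $0$ and is connected by steps in $\Delta$.
One can choose $\partial'$ such that, for every $\partial$, the following holds.

If $\partial x_0=0$ and $\omega_\gamma=0$ for all $\gamma\in\Sigma+\Delta$, then
$\partial x_\gamma=0$ for all $\gamma\in\Sigma$.
\end{lem}

Proof. View the right hand sides of (\ref{larger}.2) as linear forms in the $u_l$. For $B\subset C$ let
$M_B$ be the corresponding principal minor; it is a polynomial in the $u'_l$.

We claim that $M_B\neq 0$ if every nonempty subset of $B$ has an arrow leaving it.
Let $B_1\subset B$ be the set of vertices that have an arrow to $C\setminus B$. The variables
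$u'_l$ with $l\notin B$ appear only in the diagonal entries indexed by $B_1$. The part of $M_B$ of top degree
in these variables is thus a product of nonzero linear forms times $M_{B\setminus B_1}$.
The claim follows by induction.

On any translate of $C$ the values $\partial'x_\gamma$ can be prescribed arbitrarily, since these $x_\gamma$ are
algebraically independent over $E'$. So we can choose $\partial'$ such that the conjugates of the above minors are
nonzero on each of the finitely many translates of $C$ that meet $\Sigma$. These translates are contained in $\Sigma+\Delta$.

If $C$ is strongly connected, use $B=C\setminus\{i\}$. We see that if $\partial x_\gamma$ vanishes at one element of such a
translate, then it vanishes at all of them. Starting from $0$, the vanishing spreads through $\Sigma$.

Otherwise let $B\neq C$ be a strongly connected component that no arrow enters. Since $C$ is connected, the claim applies to $B$.
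The equations indexed by $B$ involve only the $u_l$ with $l\in B$, so these $u_l$ vanish.
Every element of $\Sigma$ lies in a translate of $B$, and we are done. \qed

\begin{lem}\label{cyclic.lem}
The group $\Gamma$ is cyclic.
\end{lem}

Proof. In case (A) we have $\Gamma\subset\z$. In case (B) assume that $\Gamma$ has rank $d\geq 2$.
Fix a norm on $\Gamma\otimes{\mathbb R}$ and let $\Gamma_N\subset\Gamma$ be the ball of radius $N$.
Intervals refer to the ordering of the integers. Note that $t<w=O(t)$, by Lemmas \ref{param.lem} and \ref{gap.lem}.
Below, all constants are independent of $N$.

Let $f(N)$ be the number of elements of $\Gamma_N\cap[0,w)$. These have different images in $\Gamma/\z w$,
hence $f(N)=O(N^{d-1})$. For a given $\partial'$, impose on $\partial$ the $f(N)+1$ linear conditions
$$
\partial x_0=0\qtq{and}\omega_\gamma=0\ \mbox{ for }\gamma\in\Gamma_N\cap[0,w).
$$
If $\gamma\geq w$ then (\ref{larger}.3) expresses $\omega_\gamma$ through terms with indices in
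$(\gamma+\Delta)\cap[\gamma-w,\gamma-t)$. If $\gamma<0$, it does so with indices in $(\gamma+\Delta)\cap(\gamma+t,\gamma+w]$.
Thus, for any fixed $c_1$, there is a $c_2$ such that $\omega_\gamma=0$ on $\Gamma_{N-c_2}\cap[-c_1w,c_1w]$.

Any $\gamma\in\Gamma\cap[0,w+t]$ can be reached from $0$ by steps in $\Delta$, staying
within a bounded distance of the segment from $0$ to $\gamma$ in $\Gamma\otimes{\mathbb R}$.
Such a path consists of integers of size $O(w)$. So, for a suitable constant $c$ and a suitable $\partial'$,
Lemma \ref{prop.lem} shows that our conditions force $\partial x_\gamma=0$ on $\Gamma_{N-c}\cap[0,w+t]$.
These $x_\gamma$ are algebraically independent over $E$. Therefore
$$
f(N-c)+\bigl|\Gamma_{N-c}\cap[w,w+t]\bigr|\leq f(N)+1.
$$
The elements of $\Gamma_{N/3}$ are integers of size $O(Nt)$, so at least $c_3N^{d-1}$ of them lie in one interval of
length $t$, where $c_3>0$. Subtracting the smallest one and adding $w$, we see that the second term on the left is
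$\geq c_3N^{d-1}$ for large $N$. Summing over $N$, we get that $f(N)$ grows at least like $N^d$. This is a contradiction. \qed

\begin{say}\label{trdeg}
We can now write $\Gamma=g\z$ and $w=(n-1)g$, where $g>0$ and $n\geq 2$ is finite. Set $\tau:=\sigma^g$.
By (\ref{larger}.3), the $n-1$ conditions $\omega_0=\omega_g=\cdots=\omega_{w-g}=0$ imply that every $\omega_\gamma$ vanishes.
Adding the condition $\partial x_0=0$ and applying Lemma \ref{prop.lem} to longer and longer intervals $\Sigma$, we conclude that
$$
E_1:=E\bigl(\tau^ix:i\in\z\bigr)\ \mbox{ has transcendence degree $\leq n$ over $E$.}
\eqno{(\ref{trdeg}.1)}
$$
By (\ref{larger}.1), the field $E_1$ also contains every $\tau^i\beta$.
\end{say}

So far we have no information about the fixed field of $\tau$ in $\bK$. It enters through the next construction.

\begin{prop}\label{fixed.prop}
There is a finite dimensional $E$-vector space $M$ with a $\tau$-semilinear automorphism,
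and a point $\pi\in\p(M)(\bK)$ fixed by this automorphism, such that
$E(\pi)\subset E_1$ and $x$ is algebraic over $E(\pi)$.
\end{prop}

Proof. The automorphism $\tau$ acts on the space of differentials $\Omega_{\bK/E_0}$, which contains
$\Omega_{E/E_0}\otimes_E\bK$. Since $c=\alpha+\beta a$, the form $\theta:=dz-\alpha\,dx-\beta\,dy$ equals
$$
\theta=x\,dc+de-\beta\,(x\,da+db).
\eqno{(\ref{fixed.prop}.1)}
$$
The same formula holds with the coefficients of $\ell'$. Differentiating $Q(\tilde P)=0$ gives that
$\sum_{i\in C}Q_{Z_i}(\tilde P)\,\sigma^i\theta=0$, and all coefficients here are nonzero.
Hence the span $\Theta$ of all the $\tau^i\theta$ is finite dimensional.

Let $M_1\subset\Omega_{E/E_0}$ be the smallest subspace such that $\Theta\subset M_1\otimes_E\bK$.
It is finite dimensional and $\tau M_1=M_1$. Set $M:=\wedge^{\dim\Theta}M_1$ and let $\pi$ be the
Pl\"ucker point of $\Theta$. It is fixed by $\tau$, and it is defined over $E_1$ by (\ref{fixed.prop}.1).

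The pairs $(S,T)$ such that $S\,dc+de-T(S\,da+db)\in\Theta$ form an algebraic set, defined over $E(\pi)$.
It is enough to show that $(x,\beta)$ is an isolated point of this set.
Every derivation $\partial'$ over $E'$ kills $\Theta$, so the set satisfies the equation
$$
S\,\partial'c+\partial'e-T\,(S\,\partial'a+\partial'b)=0.
$$
Apply $\partial'$ to $c-\beta a=c'-\beta a'$ and to $ax+b=a'x+b'$. We see that the gradient of this equation at
$(x,\beta)$ is $(a-a')\cdot(\partial'\beta,\partial'x)$.

Since $|C|\geq 2$, there are $i\neq l$ in $C$ with $A'_{il}\neq 0$. Then $x_i,\beta_i$ are algebraically independent over $E'$,
hence so are $x,\beta$. Thus the gradients span the plane and the point is isolated. \qed

\begin{lem}\label{count.lem}
Let $\tau$ be an automorphism of a field $K$ with fixed field $\f_q$, and $\psi$ a $\tau$-semilinear automorphism of $K^N$.
Let $W\subset\p^{N-1}$ be an algebraic set of dimension $\leq n$, defined by equations of degree $\leq d$.
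Then $\psi$ fixes at most $O_{N,d}(q^n)$ points of $W(K)$.
\end{lem}

Proof. Choose coset representatives $c$ for $K^\times$ modulo the elements $\tau(a)/a$. Every fixed point is represented
by a vector in one of the $\f_q$-spaces $\{v:\psi v=cv\}$. Choose an $\f_q$-basis in each of these spaces.

The union of these bases is linearly independent over $K$. Indeed, take a shortest relation $\sum a_iv_i=0$,
where $a_1=1$ and $\psi v_i=c_iv_i$. Applying $\psi$ shows that $\tau(a_i)c_i=a_ic_1$. So $c_i=c_1$ and $a_i\in\f_q$, a contradiction.

Thus, in suitable coordinates, all the fixed points lie in $\p^{N-1}(\f_q)$. By B\'ezout and induction on the dimension,
$W$ contains $O_{N,d}(q^n)$ such points. \qed

\begin{say}[Final estimate]\label{final}
Let $W\subset\p(M)$ be the Zariski closure of $\pi$ over $E$. It has dimension $\leq n$ by (\ref{trdeg}.1).
Choose a polynomial $G$ over $E$, homogeneous in its first argument, such that $G(\pi,X)$ is nonzero and has $x$ as a root.
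Let $B\subset\ell$ consist of the points whose first coordinate is a root of a nonzero polynomial $G(\pi',X)$,
where $\pi'\in W(\bK)$ is a fixed point. Then $B$ is $\ell$-definable and $P\in B$.

For each member of our sequence, let $\f_q=K\cap\f_{p^g}$ be the fixed field of $\tau$ in $K$.
Lemma \ref{count.lem} gives that $|B|=O(q^n)$. Using (\ref{generic}.1) and $(n-1)g=w\leq j$, we get that
$$
k=O\bigl((j+t+1)^c\,q^n\bigr)\qtq{and}q^{n-1}\leq p^j.
$$
Since $p^j<k\leq|K|$, we also have $q^n\leq|K|$. Thus the pair $(q,n)$ is allowed in Definition \ref{defn}.
In case (A), (\ref{param.lem}.4) now gives that
$$
k=O\bigl(\min\{q^n,\ m/q^{n-1}\}\bigr)=O(\Phi).
$$
In case (B) it gives that $k\leq m^{o(1)}\Phi$. Both contradict (\ref{setup}), and Theorem \ref{main.thm} follows. \qed
\end{say}

\end{document}
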